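\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}
\title[The necessary part of the Treves conjecture]{On the Failure of the Necessary Part of the Treves Conjecture for sums of squares of vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Treves conjectured that a sum of squares of real analytic vector fields cannot be analytic hypoelliptic if its characteristic variety has a non symplectic Poisson stratum. We disprove this in every dimension $n\geq5$. We also disprove his earlier conjecture of 1978, by constructing an analytic hypoelliptic sum of squares whose characteristic manifold contains Treves curves. The operators have polynomial coefficients, satisfy H\"ormander's condition at step two, and are $G^s$-hypoelliptic in every open set for every $s\geq1$. A third example shows that an analytic hypoelliptic sum of squares need not be microlocally analytic hypoelliptic.
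\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider operators of the form
\begin{equation}\label{P}
P=\sum_{j=1}^{d}X_j^2,
\end{equation}
where the $X_j$ are real vector fields with real analytic coefficients satisfying H\"ormander's condition \cite{H67}. The length of the brackets needed in that condition gives a minimal Gevrey regularity. For solutions this goes back to M.~Derridj and C.~Zuily (\cite{DZ}, 1973), with a microlocal version in \cite{ABC}. For analytic and Gevrey vectors, microlocal results were obtained by G.~Chinni and M.~Derridj (\cite{CD22}, \cite{CD24}). When $P$ is not elliptic, these results do not go below the Gevrey order two. The main problem of the subject is to decide which operators \eqref{P} are analytic hypoelliptic. Our purpose is to show that the geometric conditions which have long been expected to be necessary for this are not necessary.

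M.S.~Baouendi and C.~Goulaouic (\cite{BG}, 1972) found the first operator \eqref{P} which is not analytic hypoelliptic. F.~Treves (\cite{T78}, 1978) and D.S.~Tartakoff (\cite{Ta}, 1980) proved analytic hypoellipticity when the characteristic variety $\Char(P)$ is a symplectic manifold on which the principal symbol vanishes exactly to order two; see also \cite{M81}. A regular curve in a manifold $\Char(P)$ is called a \emph{Treves curve} if, at each of its points, it is symplectically orthogonal to the whole tangent space of $\Char(P)$. In \cite{T78} Treves made the following conjecture.

\smallskip
\noindent\textbf{(A)} \emph{If $\Char(P)$ is an analytic manifold containing a Treves curve, then $P$ is not analytic hypoelliptic.}
\smallskip

Later (\cite{T99}, 1999; see also \cite{BT}, \cite{T06}) he introduced a stratification of $\Char(P)$, and conjectured that $P$ is analytic hypoelliptic if and only if all its strata are symplectic. The necessary part reads as follows.

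\smallskip
\noindent\textbf{(B)} \emph{If a Poisson--Treves stratum is not symplectic, then $P$ is not analytic hypoelliptic.}
\smallskip

The sufficient part was disproved by P.~Albano, A.~Bove and M.~Mughetti (\cite{ABM}, see also \cite{BM17}), who single out (B) as an open problem. Many classes of operators behave as (A) and (B) predict. We mention the work of G.~M\'etivier (\cite{M80}, 1980), of M.~Christ (\cite{Chr}, 1994) and of O.~and R.D.~Costin \cite{CC}. We refer to \cite{BM20} for a survey, and to \cite{Chi}, \cite{BM26} for recent work in two variables.

The results closest to ours concern weaker notions of regularity. P.D.~Cordaro and A.A.~Himonas (\cite{CH}, 1994) showed that Treves curves are compatible with global analytic regularity on a torus. N.~Hanges (\cite{Ha}, 2004) found an operator with closed Treves curves which is analytic hypoelliptic in the sense of germs at one point; see \cite{BDT} and \cite{BTa} for further examples. Hanges' operator is not analytic hypoelliptic in any neighborhood of that point, and so it agrees with the conjectures, as is explained in \cite{BDT}.

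We show that both (A) and (B) are false. The reason for expecting them is that analytic singularities can be carried by the null leaves of a non symplectic stratum. In our examples every nontrivial leaf is a circle \emph{contained in a single cotangent fiber}. No open set of the base can cut such a leaf. Hence, as soon as $Pu$ is analytic near a point, it is microlocally analytic along the whole of each leaf over that point, and this turns out to be enough.

To remove the singularities on a compact leaf we deform the weight of the F.B.I. transform. This method is due to J.~Sj\"ostrand (\cite{S83}, see also \cite{GS}, \cite{AB}). We give a complete proof of the version that we need. What is new is the use of leaves lying in the fibers and the construction of operators having only such leaves.

\section{Notations, definitions, preliminary facts and main results}

From now on the vector fields $X_j=\sum_k a_{jk}(x)\partial_{x_k}$ have real polynomial coefficients on $\R^n$. We call $f_j=\sum_k a_{jk}(x)\xi_k$ the symbol of $X_j$, and we set $f=(f_1,\dots,f_d)$. Thus $\Char(P)=\{f=0\}\subset T^*\R^n\setminus0$. The symplectic form is denoted by $\sigma$, and $\{f,g\}=\partial_\xi f\cdot\partial_xg-\partial_xf\cdot\partial_\xi g$. H\"ormander's condition at step two is
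\begin{equation}\label{H2}
\text{the fields $X_j$ and $[X_j,X_k]$ span $\R^n$ at every point.}
\end{equation}

Let $G^s$, $s\geq1$, be the Gevrey class of order $s$, and let $WF_s$ be the corresponding wave front set. The case $s=1$ is the analytic one.

\begin{definition}
The operator $P$ is \emph{$G^s$-hypoelliptic} if, for every open set $V\subset\R^n$ and every $u\in\mathcal D'(V)$, $Pu\in G^s(V)$ implies $u\in G^s(V)$. When $s=1$ we say that $P$ is \emph{analytic hypoelliptic}.
\end{definition}

For a tempered distribution $u$ and $0<h\leq1$, put
\[
\mathcal T_hu(x,\xi)=\int e^{-|x-x'|^2/2h-ix'\cdot\xi/h}\,u(x')\,dx'.
\]
On every compact set $\mathcal T_hu=O(h^{-M})$ for some $M$. We use the standard characterization of $WF_s$ (see \cite{S82} for $s=1$, and e.g. \cite{GBJ}): a point $\rho\in T^*\R^n\setminus0$ is not in $WF_s(u)$ if and only if there are $C,c>0$ and a neighborhood of $\rho$ on which
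\begin{equation}\label{FBI}
|\mathcal T_hu|\leq Ce^{-ch^{-1/s}},\qquad 0<h\leq1.
\end{equation}

By a \emph{stratification} of $\Char(P)$ we mean a locally finite partition into connected analytic submanifolds such that the closure of each stratum is a union of strata. The \emph{Poisson--Treves strata} (\cite{T99}, \cite{BT}, \cite{ABM}) are obtained in three steps. One first decomposes $\Char(P)$ into analytic manifolds by removing successive singular loci. One then subdivides according to the rank of the restriction of $\sigma$. Finally one subdivides according to the length of the shortest non vanishing bracket of the $f_j$. Under \eqref{H2} the last step changes nothing.

We now define the operators. The variables are $(x,t,y)$, with $x\in\R^2$ and $t\in\R$, and the dual variables are $(\xi,\tau,\eta)$. We identify $x$ with $x_1+ix_2$ and we write $\zeta=\xi_1+i\xi_2$. If $g$ is a complex valued polynomial, linear in the dual variables, we denote by $\mathcal S(g)$ the sum of the squares of the two real vector fields with symbols $\re g$ and $\im g$. All the examples involve the three dimensional manifold
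\begin{equation}\label{Sigma}
\Sigma=\{x=0,\ y=0,\ \eta=0,\ |\zeta|=|\tau|\neq0\}.
\end{equation}
The restriction of $\sigma$ to $\Sigma$ is $d\tau\wedge dt$. Its null leaves are the circles
\begin{equation}\label{gamma}
\gamma_{t_0,\tau_0}=\Sigma\cap\{t=t_0,\ \tau=\tau_0\},\qquad\tau_0\neq0,
\end{equation}
and each of them lies in one cotangent fiber.

For the first operator $y=y_1+iy_2\in\C$. On $\R^5$ we set
\begin{equation}\label{P1}
P_1=\Delta_y+\mathcal S(\tau y-\zeta\bar y)+\mathcal S\big(\tau y(x-iy^2)\big).
\end{equation}
In real notation,
\begin{multline*}
P_1=\partial_{y_1}^2+\partial_{y_2}^2
+(y_1\partial_t-y_1\partial_{x_1}-y_2\partial_{x_2})^2
+(y_2\partial_t+y_2\partial_{x_1}-y_1\partial_{x_2})^2\\
+(y_1^2+y_2^2)\big[(x_1+2y_1y_2)^2+(x_2-y_1^2+y_2^2)^2\big]\partial_t^2 .
\end{multline*}

\begin{theorem}\label{T1}
The operator $P_1$ satisfies \eqref{H2} and is $G^s$-hypoelliptic for every $s\geq1$. In particular it is analytic hypoelliptic. The two components of $\Sigma$ are non symplectic Poisson--Treves strata of $\Char(P_1)$. Moreover, every stratification of $\Char(P_1)$ has a stratum of dimension three.
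\end{theorem}

For the second operator $y=(Y_0,\dots,Y_9)\in\C^{10}$. We put
\begin{align*}
g_k&=\tau Y_k-\zeta Y_{k-1}\qquad(k=1,3,5,7,9),\\
g_k&=\tau Y_k-\bar\zeta Y_{k-1}\qquad(k=2,4,6,8),\\
g_{10}&=\bar\zeta(Y_9-x)+\tau(Y_0-3Y_2+2Y_4+2Y_6-3Y_8)\\
&\qquad+\tau(Y_0+Y_2)\big[(\re Y_6)^4+(\im(Y_6+Y_8))^2\big],
\end{align*}
and we define on $\R^{23}$ the sum of forty squares
\begin{equation}\label{P2}
P_2=\Delta_y+\sum_{k=1}^{10}\mathcal S(g_k).
\end{equation}

\begin{theorem}\label{T2}
The operator $P_2$ satisfies \eqref{H2} and is $G^s$-hypoelliptic for every $s\geq1$. The forty symbols have independent differentials on $\Char(P_2)$. Thus $\Char(P_2)$ is an analytic manifold on which the principal symbol vanishes exactly to order two. This manifold is symplectic outside $\Sigma$, and every circle \eqref{gamma} is a Treves curve.
\end{theorem}

\begin{corollary}\label{C}
Conjecture {\rm(B)} is false in every dimension $n\geq5$. Conjecture {\rm(A)} is false in every dimension $n\geq23$.
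\end{corollary}

Our last result shows that this mechanism separates local from microlocal regularity. In the smooth category such a separation was found by C.~Parenti and L.~Rodino \cite{PR}, but there it cannot occur for operators \eqref{P}, which are subelliptic. With $y\in\C$ again, we set on $\R^5$
\begin{equation}\label{P3}
P_3=\Delta_y+\mathcal S(\tau y-\zeta\bar y)+\mathcal S(\tau yx)+\mathcal S(\tau y^3).
\end{equation}

\begin{theorem}\label{T3}
The operator $P_3$ satisfies \eqref{H2} and is $G^s$-hypoelliptic for every $s\geq1$. However, there are $u\in L^\infty(\R^5)$ and $\rho_0\in\Sigma$ such that $\rho_0\notin WF_1(P_3u)$, while $\rho_0\in WF_s(u)$ for every $1\leq s<3/2$.
\end{theorem}

\subsection{Remarks on the scope of the results}
Theorem \ref{T2} shows that (B) cannot be repaired by choosing a different stratification. Indeed, some stratum must contain an arc of a Treves curve, and such a stratum is not symplectic.

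Our theorems concern analytic hypoellipticity in its usual sense, which is the one in (A) and (B). We do not claim that $P_1$ or $P_2$ is microlocally analytic hypoelliptic, so the microlocal variant of (B) (see \cite{T06}) is not decided here. Neither do we treat dimensions $n\leq4$, or Treves curves whose projection on the base is not a point.

\subsection{Admissible functions and regular points}
For $\rho\in T^*\R^n\setminus0$, let $\mathcal I_\rho$ be the ideal generated by $f_1,\dots,f_d$ in the ring of germs of real analytic functions at $\rho$.

\begin{definition}
A real valued analytic function $\Psi$ on an open set $U\subset T^*\R^n\setminus0$ is \emph{admissible} if $\{\Psi,\mathcal I_\rho\}\subset\mathcal I_\rho$ for every $\rho\in U$.
\end{definition}

By Leibniz' rule it is enough to check this condition on a set of generators, and the admissible functions form an algebra containing the constants. The condition is empty at non characteristic points.

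\begin{definition}
A point $\rho\in\Char(P)$ is \emph{regular} if $\mathcal I_\rho$ has generators $e_1,\dots,e_l$ such that the matrix $(\{e_i,e_k\}(\rho))$ is invertible.
\end{definition}

Equivalently, the $e_i$ have independent differentials and their zero set is symplectic near $\rho$.

\section{Basic microlocal estimate}

In this section and in the next one we assume \eqref{H2}. On the complexified phase space we use the coordinates
\[
z=\frac{x-i\xi}{\sqrt2},\qquad w=\frac{x+i\xi}{\sqrt2}.
\]
The real phase space is $\{w=\bar z\}$, and we identify it with $\C^n_z$. The holomorphic extension of a real analytic function $g$ is written $g(z,w)$. We have
\begin{equation}\label{PB}
\{f,g\}=i(\partial_wf\cdot\partial_zg-\partial_zf\cdot\partial_wg).
\end{equation}
For functions on $\C^n_z$, the symbols $\partial$ and $\bar\partial$ denote the holomorphic and antiholomorphic gradients, and $dL$ is Lebesgue measure.

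The Bargmann transform of a tempered distribution is the entire function
\[
Bu(z)=\int e^{-(z^2-2\sqrt2\,z\cdot x'+x'^2)/2h}\,u(x')\,dx'.
\]
It satisfies
\begin{equation}\label{BT}
|Bu(z)|\,e^{-|z|^2/2h}=|\mathcal T_hu(x,\xi)|.
\end{equation}
It transforms multiplication by $x$ into $(z+h\partial)/\sqrt2$, and $-ih\partial_x$ into $i(z-h\partial)/\sqrt2$. Hence $B(-ihX_ju)=A_jBu$, where $A_j$ is a polynomial in $h$, $z$ and $h\partial$ with semiclassical principal symbol $f_j(z,w)$. We set $A=\sum_jA_j^2$, so that
\begin{equation}\label{AB}
ABu=-h^2B(Pu).
\end{equation}

Let $\Psi$ be admissible in $U$, and let $U'\Subset U$ be open. The following lemma is proved in the Appendix.

\begin{lemma}\label{weight}
There are $\eps_0,C>0$ and a real valued analytic function $\varphi_\eps(z)$, defined for $(\eps,z)$ near $[0,\eps_0]\times\overline{U'}$, such that on this compact set
\begin{equation}\label{phi}
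\varphi_\eps=|z|^2+2\eps\Psi+O(\eps^2),
\end{equation}
and the vector $F(z)=f(z,\partial\varphi_\eps(z))\in\C^d$ satisfies
\begin{equation}\label{ImF}
|\im F|\leq C\eps|F|.
\end{equation}
\end{lemma}

For $E\subset U'$ we write $\|v\|_{\eps,E}^2=\int_E|v|^2e^{-\varphi_\eps/h}\,dL$.

\begin{proposition}\label{basic}
Let $\chi\in C_0^\infty(U')$ with $0\leq\chi\leq1$. Let $K=\{\chi=1\}$, and let $S$ be the closure of $\{0<\chi<1\}$. There is a constant $C$ such that, for all sufficiently small $\eps\geq0$ and $h>0$ and every entire function $v$,
\begin{equation}\label{est}
h\|v\|_{\eps,K}\leq C\big(\|Av\|_{\eps,\supp\chi}+\|v\|_{\eps,S}\big).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{basic}}
Put $d\mu=|v|^2e^{-\varphi_\eps/h}dL$ and $b_j(z)=(\partial_wf_j)(z,\bar z)\in\C^n$. Since $f_j$ is real, $(\partial_zf_j)(z,\bar z)=\bar b_j$. Therefore, by \eqref{PB},
\begin{equation}\label{omega}
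\omega_{jk}:=\{f_j,f_k\}=-2\im(b_j\cdot\bar b_k)
\end{equation}
on the real phase space. We need the following form of the C\'ordoba--Fefferman formula \cite{CF}.

\begin{lemma}\label{parts}
For $m\in C_0^\infty(U')$ we have
\begin{align}
\int m\,A_jv\,\overline{A_kv}\,e^{-\varphi_\eps/h}dL&=\int\big[m(F_j\bar F_k-h\,b_j\cdot\bar b_k)+R\big]d\mu,\label{q1}\\
\int m\,A_j^2v\,\bar v\,e^{-\varphi_\eps/h}dL&=\int\big[m(F_j^2-h|b_j|^2)+R'\big]d\mu.\label{q2}
\end{align}
Here $R$ and $R'$ are supported in $\supp m$ and are bounded by $C_m(h|F|+\eps h+h^2)$.
\end{lemma}

\begin{proof}
Transposition followed by conjugation with the weight replaces $h\partial$ by $\partial\varphi_\eps-h\partial$. Thus
\[
Q_j:=e^{\varphi_\eps/h}\,{}^t\!A_j\,e^{-\varphi_\eps/h}=F_j-h\,\beta_j\cdot\partial+hc_j+h^2Q_j',
\qquad\beta_j=(\partial_wf_j)(z,\partial\varphi_\eps).
\]
The function $c_j$ and the coefficients of the differential operator $Q_j'$ are bounded with all their derivatives, uniformly in $\eps$ and $h$.

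Since $v$ is holomorphic, $A_jv\,\overline{A_kv}=A_j\bar A_k|v|^2$ and $A_j^2v\,\bar v=A_j^2|v|^2$, where a bar over an operator denotes the complex conjugate operator. Integrating by parts, the left hand sides of \eqref{q1} and \eqref{q2} become $\int\bar Q_kQ_jm\,d\mu$ and $\int Q_j^2m\,d\mu$. Now
\begin{align*}
\bar Q_kQ_jm&=m(F_j\bar F_k-h\,\bar\beta_k\cdot\bar\partial F_j)+O(h|F|+h^2),\\
Q_j^2m&=m(F_j^2-h\,\beta_j\cdot\partial F_j)+O(h|F|+h^2).
\end{align*}
Finally, $\beta_j$ and $\bar\partial F_j$ equal $b_j+O(\eps)$, and $\partial F_j=\bar b_j+O(\eps)$.
\end{proof}

We set
\[
I_1=\int\chi|F|^2d\mu,\qquad I_2=h\int\chi\sum_j|b_j|^2d\mu,\qquad I_3=h\int\chi\,d\mu.
\]
We denote by $\mathcal R$ any quantity bounded in absolute value by
\[
C(\eps+\sqrt h)(I_1+I_3)+C\mu(S).
\]
Since $h|F|\leq\sqrt h\,(|F|^2+h)$ and $\supp\chi=K\cup S$, the integrals of the remainders in Lemma \ref{parts} are of this type whenever $\supp m\subset\supp\chi$. By \eqref{q2} and \eqref{ImF},
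\begin{equation}\label{e1}
\re\int\chi\,Av\,\bar v\,e^{-\varphi_\eps/h}dL=I_1-I_2+\mathcal R.
\end{equation}

Fix $\kappa>0$ so small that the Hermitian matrix $(\delta_{jk}+i\kappa\omega_{jk})$ is non negative on $\supp\chi$. We apply \eqref{q1} with $m=\chi(\delta_{jk}+i\kappa\omega_{jk})$ and sum over $j,k$. The sum of the left hand sides is non negative. Since $\omega$ is skew symmetric, \eqref{ImF} and \eqref{omega} give
\[
\sum_{j,k}\omega_{jk}F_j\bar F_k=O(\eps|F|^2),\qquad
\sum_{j,k}\omega_{jk}\,b_j\cdot\bar b_k=-\frac i2|\omega|^2,
\]
where $|\omega|^2=\sum\omega_{jk}^2$. We obtain
\[
\frac{\kappa h}2\int\chi|\omega|^2d\mu\leq I_1-I_2+\mathcal R.
\]
By \eqref{H2}, $|\omega|^2+|F|^2\geq c>0$ on $\supp\chi$ when $\eps$ is small. Since $hI_1$ is of type $\mathcal R$, it follows that $I_3\leq C(I_1-I_2)+\mathcal R$. We also have $I_2\leq CI_3$. Hence
\[
I_1+I_3=(I_1-I_2)+I_2+I_3\leq C(I_1-I_2)+\mathcal R.
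\]
We insert \eqref{e1} and, for small $\eps$ and $h$, absorb the first part of $\mathcal R$ in the left hand side. This yields
\[
h\|v\|_{\eps,K}^2\leq I_1+I_3\leq C\|Av\|_{\eps,\supp\chi}\big(\|v\|_{\eps,K}+\|v\|_{\eps,S}\big)+C\|v\|_{\eps,S}^2.
\]
Multiplying by $h$ we deduce \eqref{est}. \qed

\section{A criterion for analytic and Gevrey hypoellipticity}

We fix $s\geq1$. The next proposition is Sj\"ostrand's deformation argument \cite{S83}, in a form adapted to compact sets.

\begin{proposition}\label{compact}
Let $u$ be a tempered distribution. Let $\Psi\geq0$ be admissible in $U$, and assume that $WF_s(Pu)\cap U=\emptyset$. If the set
\[
Z=\{\rho\in WF_s(u)\cap U:\ \Psi(\rho)=0\}
\]
is compact, then it is empty.
\end{proposition}

\begin{proof}
Choose $U'\Subset U$ containing $Z$, and $\chi$ as in Proposition \ref{basic} with $\chi=1$ near $Z$. Then $S\cap Z=\emptyset$. So there is $\delta>0$ such that $\Psi>2\delta$ on the compact set $S\cap WF_s(u)$. The compact set $S'=S\cap\{\Psi\leq2\delta\}$ does not meet $WF_s(u)$.

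Let $v=Bu$. By \eqref{FBI}, \eqref{BT} and \eqref{AB}, there are $c,M>0$ such that
\[
\|v\|_{0,S'}^2+\|Av\|_{0,\supp\chi}^2\leq Ce^{-ch^{-1/s}},\qquad\|v\|_{0,S}^2\leq Ch^{-M}.
\]
Fix $\eps_1>0$ with $4\delta\eps_1\leq c$, so small that for $\eps\leq\eps_1$ Proposition \ref{basic} applies and
\[
\big|\varphi_\eps-|z|^2-2\eps\Psi\big|\leq\eps\delta\quad\text{on }U'.
\]
We take $\eps=\eps_1h^{1-1/s}$ and put $\lambda=\eps/h=\eps_1h^{-1/s}$. We have $\varphi_\eps\geq|z|^2-\eps\delta$ on $U'$, and $\varphi_\eps\geq|z|^2+3\eps\delta$ on $S\setminus S'$. Therefore
\[
\|v\|_{\eps,S}^2+\|Av\|_{\eps,\supp\chi}^2\leq Ch^{-M}e^{-3\delta\lambda}.
\]
Let $W\subset K$ be an open neighborhood of $Z$ on which $2\Psi<\delta$. There $\varphi_\eps\leq|z|^2+2\eps\delta$. So, for small $h$, \eqref{est} gives
\[
\|v\|_{0,W}^2\leq e^{2\delta\lambda}\|v\|_{\eps,K}^2\leq Ch^{-M-2}e^{-\delta\lambda}.
\]
We apply the mean value inequality to $v$ on balls of radius $h$, where $|z|^2/h$ has bounded oscillation. This gives \eqref{FBI} near every point of $Z$. Since $Z\subset WF_s(u)$, the set $Z$ is empty.
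\end{proof}

As a first consequence we recover, for our operators, microlocal ellipticity and the microlocal form of the theorem of Treves and Tartakoff.

\begin{corollary}\label{reg}
Let $\rho$ be non characteristic or regular. If $\rho\notin WF_s(Pu)$, then $\rho\notin WF_s(u)$.
\end{corollary}

\begin{proof}
Let $U$ be a small neighborhood of $\rho$, and let $a_1,\dots,a_{2n}$ be affine coordinates centered at $\rho$. If $\rho$ is non characteristic, we apply Proposition \ref{compact} with $\Psi=\sum a_\nu^2$.

Let $\rho$ be regular. By the first case, $WF_s(u)\cap U\subset\Char(P)$. As in Dirac's treatment of constraints, we solve the linear system
\[
\sum_ic_{\nu i}\{e_i,e_k\}=\{a_\nu,e_k\},\qquad k=1,\dots,l,
\]
and we put $\tilde a_\nu=a_\nu-\sum_ic_{\nu i}e_i$. Then $\{\tilde a_\nu,e_k\}=-\sum_i\{c_{\nu i},e_k\}e_i$, so $\tilde a_\nu$ is admissible. The only zero of $\Psi=\sum\tilde a_\nu^2$ on $\Char(P)\cap U$ is $\rho$, and Proposition \ref{compact} applies again.
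\end{proof}

\begin{theorem}\label{crit}
Let $P$ satisfy \eqref{H2}, and let $\Gamma\subset\Char(P)$ contain all the characteristic points which are not regular. Let $\Psi_1,\dots,\Psi_p$ be admissible in an open neighborhood $U$ of $\Gamma$. Assume that every level set of the map $(\Psi_1,\dots,\Psi_p):\Gamma\to\R^p$ is a compact subset of a single cotangent fiber. Then $P$ is $G^s$-hypoelliptic for every $s\geq1$.
\end{theorem}

\begin{proof}
Let $Pu\in G^s(V)$, and let $V_0\Subset V$ be open. Multiplying $u$ by a function in $C_0^\infty(V)$ equal to one on $V_0$, we may assume that $u$ has compact support and that $Pu\in G^s(V_0)$. By Corollary \ref{reg},
\[
WF_s(u)\cap T^*V_0\subset\Gamma.
\]
Suppose that $\rho$ belongs to the left hand side, and let $\gamma\subset\Gamma$ be the level set through $\rho$. Since $\gamma$ lies in the fiber of $\rho$, it is contained in $T^*V_0$. The function $\Psi=\sum_i(\Psi_i-\Psi_i(\rho))^2$ is admissible in $U\cap T^*V_0$. The corresponding set $Z$ is $WF_s(u)\cap\gamma$, which is compact and contains $\rho$. This contradicts Proposition \ref{compact}. Hence $u\in G^s(V_0)$.
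\end{proof}

\section{The counterexamples to the conjectures}

In both examples we apply Theorem \ref{crit} with $\Gamma=\Sigma$. The coefficients do not depend on $t$, so $\Psi_1=\tau$ is admissible. We shall find an admissible function $\Psi_2$ whose restriction to $\Sigma$ is a non zero constant multiple of $t\tau$. The level sets of $(\Psi_1,\Psi_2)$ on $\Sigma$ are then the circles \eqref{gamma}, as the criterion requires.

\subsection{Proof of Theorem \ref{T1}}
The brackets of $\partial_{y_1}$, $\partial_{y_2}$ with the two fields in $\mathcal S(\tau y-\zeta\bar y)$ include $\partial_t-\partial_{x_1}$, $\partial_t+\partial_{x_1}$ and $-\partial_{x_2}$. This proves \eqref{H2}.

\smallskip
\noindent\textbf{The characteristic variety.}
At a characteristic point $\eta=0$, and so $(\zeta,\tau)\neq0$. If $y\neq0$, the equation $\tau y=\zeta\bar y$ gives $|\zeta|=|\tau|\neq0$. Hence $\Char(P_1)$ is the disjoint union of
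\[
C_0=\{y=0,\ \eta=0\}\quad\text{and}\quad
C_1=\{\eta=0,\ y\neq0,\ \tau\neq0,\ x=iy^2,\ \zeta=\tau y/\bar y\}.
\]
These are manifolds of dimensions six and four. Taking closures in $T^*\R^5\setminus0$, we have $\overline{C_1}\setminus C_1=\Sigma\subset C_0$.

Let $\rho\in C_0\setminus\Sigma$. If $|\zeta|\neq|\tau|$ at $\rho$, the real linear map $y\mapsto\tau y-\zeta\bar y$ is invertible, its determinant being $\tau^2-|\zeta|^2$. If $|\zeta|=|\tau|$, then $\tau\neq0$ and $x\neq0$, so $\tau(x-iy^2)$ does not vanish at $\rho$. In both cases $\mathcal I_\rho$ is generated by $y_1,y_2,\eta_1,\eta_2$, and $\rho$ is regular.

Let $\rho\in C_1$. Then $\mathcal I_\rho$ is generated by $\eta_1,\eta_2$ and by the real and imaginary parts of $\zeta-\tau y/\bar y$ and $x-iy^2$. These six functions have independent differentials. In the coordinates $(y,t,\tau)$ on $C_1$, the canonical one form is
\[
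\tau\,dt+\re(\bar\zeta\,dx)=\tau\big(dt+\re(2i\bar y\,dy)\big)=\tau\big(dt-2y_1dy_2+2y_2dy_1\big).
\]
The form in the last parentheses is a contact form. So $C_1$ is symplectic, and $\rho$ is regular.

\smallskip
\noindent\textbf{Hypoellipticity.}
Put
\begin{equation}\label{Euler}
\Psi_2=2t\tau+2x\cdot\xi+y\cdot\eta,
\end{equation}
where the dots are real scalar products. The derivation $\{\Psi_2,\cdot\}$ gives the weights $2,2,1$ to $x,t,y$ and the opposite weights to $\xi,\tau,\eta$. It multiplies $\eta$ and $\tau y-\zeta\bar y$ by $-1$, and it multiplies $\tau y(x-iy^2)$ by $1$. Thus $\Psi_2$ is admissible. It equals $2t\tau$ on $\Sigma$, and Theorem \ref{crit} applies.

\smallskip
\noindent\textbf{The strata.}
Every neighborhood of a point of $\Sigma$ contains points where $\Char(P_1)$ has dimension six and points where it has dimension four. So $\Sigma$ is the singular locus. The form $\sigma$ has constant rank $6$, $4$ and $2$ on $C_0\setminus\Sigma$, $C_1$ and $\Sigma$ respectively. The Poisson--Treves strata are therefore the connected components of these three manifolds.

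Now consider an arbitrary stratification. Its six dimensional strata lie in $C_0$, and their union is dense in $C_0$. So $C_0$ is a union of strata. The same then holds for its complement $C_1$, for $\overline{C_1}$, and for $\Sigma=\overline{C_1}\setminus C_1$. One of the strata contained in $\Sigma$ must have dimension three. \qed

\subsection{Proof of Theorem \ref{T2}}
The fields $\partial_{x_1}$, $\partial_{x_2}$, $\partial_t$ are brackets of the $y$-derivatives with the fields in $\mathcal S(g_1)$. This proves \eqref{H2}. On $\Char(P_2)$ we again have $\eta=0$ and $(\zeta,\tau)\neq0$.

We use the following remark. Suppose that $\mathcal I_\rho$ is generated by $\eta$ and by twenty real functions which do not depend on $\eta$ and whose Jacobian matrix $J$ with respect to $y$ is invertible. Then $\rho$ is regular, since the matrix of Poisson brackets has the form $\left(\begin{smallmatrix}0&{}^tJ\\-J&*\end{smallmatrix}\right)$.

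\smallskip
\noindent\textbf{The characteristic variety.}
When $\tau=0$ we have $\zeta\neq0$ and
\[
(g_1,\dots,g_{10})=\big(-\zeta Y_0,\,-\bar\zeta Y_1,\,\dots,\,-\zeta Y_8,\ \bar\zeta(Y_9-x)\big).
\]
So the characteristic points with $\tau=0$ are regular.

Let $\tau\neq0$, and put $r=|\zeta|/|\tau|$. The real and imaginary parts of $g_1,\dots,g_9$ generate the same ideal as those of
\begin{align*}
Y_{2k}'&=Y_{2k}-r^{2k}Y_0&&(1\leq k\leq4),\\
Y_{2k+1}'&=Y_{2k+1}-(\zeta/\tau)\,r^{2k}Y_0&&(0\leq k\leq4).
\end{align*}
We have the identity
\[
r^{10}-3r^8+2r^6+2r^4-3r^2+1=(1+r^2)(r^2-1)^4.
\]
Hence, modulo this ideal, $g_{10}$ is equal to
\begin{equation}\label{Phi}
\Phi=\tau(1+r^2)\,NY_0-\bar\zeta x,
\end{equation}
where
\[
N=(r^2-1)^4+(r^6\re Y_0)^4+\big(r^6(1+r^2)\im Y_0\big)^2.
\]
Thus $\mathcal I_\rho$ is generated by $\eta$ and by the real and imaginary parts of $Y'=(Y'_1,\dots,Y'_9)$ and $\Phi$.

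The real Jacobian determinant of the map $Y_0\mapsto NY_0$ is
\[
N\,(N+Y_0\cdot\nabla_{Y_0}N)\geq N^2.
\]
So a characteristic point is regular unless $N=0$. This equation means $r=1$ and $Y_0=0$, and then $y=0$ and $x=0$. Hence all the characteristic points outside $\Sigma$ are regular.

The manifold $\Sigma$ is contained in $\Char(P_2)$, and at its points $d\Phi=-\bar\zeta\,dx$. So the forty generators have independent differentials there too. The forty original symbols generate the same ideal, and therefore their differentials are independent on the whole of $\Char(P_2)$.

At a point of $\Sigma$, every vector tangent to $\Char(P_2)$ satisfies $dx=0$. A vector tangent to a circle \eqref{gamma} is a combination of $\partial_{\xi_1}$ and $\partial_{\xi_2}$, so it is symplectically orthogonal to all such vectors. Thus these circles are Treves curves.

\smallskip
\noindent\textbf{The second admissible function.}
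We work in $U=\{\tau\neq0,\ \zeta\neq0\}$. Let $\theta$ be a local determination of $\arg\zeta$, and put
\[
\varrho=r-\frac1r,\qquad T=t+\frac{x\cdot\xi}\tau,\qquad q=\frac{x\cdot\xi}{r+1/r},\qquad\ell=\im(\bar\zeta x).
\]
Since $x\cdot d\xi=(x\cdot\xi)\,d\log|\zeta|+\ell\,d\theta$ and $d\varrho=(r+1/r)\,dr/r$, we have
\[
x\cdot d\xi+t\,d\tau=T\,d\tau+q\,d\varrho+\ell\,d\theta.
\]
So $(T,q,\ell;\tau,\varrho,\theta)$ are local canonical coordinates in the space of the variables $(x,t;\xi,\tau)$. The function $\Psi_0=6T\tau-q\varrho$ is single valued on $U$, and
\[
\{\Psi_0,\cdot\}=6T\partial_T-6\tau\partial_\tau-q\,\partial_q+\varrho\,\partial_\varrho.
\]
This derivation multiplies $\varrho$, $q/\tau$ and $\ell/\tau$ by $1$, $5$ and $6$ respectively.

Next we set
\[
a=r^5\re Y_0,\qquad b=r^4(1+r^2)\im Y_0,\qquad N_0=\varrho^4+a^4+b^2.
\]
Then $N=r^4N_0$, and \eqref{Phi} becomes
\[
\re\Phi=\tau(r+1/r)\,(N_0a-q/\tau),\qquad\im\Phi=\tau\,(N_0b-\ell/\tau).
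\]
So in $U$ the ideal is generated by
\begin{equation}\label{gen}
\eta,\qquad\re Y',\quad\im Y',\qquad N_0a-q/\tau,\qquad N_0b-\ell/\tau.
\end{equation}

The functions $(x,t,\xi,\tau,a,b,Y')$ are coordinates in the space of the variables $(x,t,\xi,\tau,y)$, where $\tau\zeta\neq0$. In these coordinates we define the vector field
\[
\mathcal V=\{\Psi_0,\cdot\}+a\,\partial_a+2b\,\partial_b,
\]
the first term acting only on $(x,t,\xi,\tau)$. We have $\mathcal VY'=0$ and $\mathcal VN_0=4N_0$. Hence $\mathcal V$ multiplies the last two generators in \eqref{gen} by $5$ and $6$.

In the original coordinates $\mathcal V=\{\Psi_0,\cdot\}+\alpha\cdot\partial_y$, where $\alpha=\alpha(x,t,\xi,\tau,y)$ is real analytic with values in $\R^{20}$. We put
\[
\Psi_2=\Psi_0+\alpha\cdot\eta.
\]
Then $\{\Psi_2,\eta_i\}=-(\partial_{y_i}\alpha)\cdot\eta$. For every function $e$ independent of $\eta$,
\[
\{\Psi_2,e\}=\mathcal Ve+\sum_i\{\alpha_i,e\}\,\eta_i.
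\]
Applying this to the generators \eqref{gen}, we see that $\Psi_2$ is admissible in $U$. It equals $6t\tau$ on $\Sigma$, and Theorem \ref{crit} applies. \qed

\subsection{Proof of Corollary \ref{C}}
We add new variables $x'_l$, with dual variables $\xi'_l$, and we add to $P_1$ or $P_2$ the operator
\[
\sum_l\Big(\partial_{x'_l}^2+(x'_l\partial_{x_1})^2+(x'_l\partial_{x_2})^2+(x'_l\partial_t)^2\Big).
\]
Condition \eqref{H2} still holds. At a characteristic point $(\xi,\tau)\neq0$, so the new ideal is generated by the old one together with $x'$ and $\xi'$. The characteristic variety is the old one, placed at $x'=\xi'=0$, with the same strata and the same Treves curves. Regular points remain regular, and $\Psi_1$, $\Psi_2$ remain admissible. We conclude by Theorem \ref{crit}. \qed

\section{Local regularity without microlocal regularity}

In this section we prove Theorem \ref{T3}. Condition \eqref{H2} holds as for $P_1$. If $\tau y^3=0$ and $\tau y=\zeta\bar y$ with $y\neq0$, then $\tau=\zeta=0$. Hence $\Char(P_3)=\{y=\eta=0\}$. As for $P_1$, the points outside $\Sigma$ are regular, and $\tau$ and the function \eqref{Euler} are admissible. By Theorem \ref{crit}, $P_3$ is $G^s$-hypoelliptic for every $s\geq1$.

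It remains to construct $u$. In what follows we identify $\xi$ with $\zeta$. On functions of the form $\int e^{ik(t+x\cdot\xi)}W(y,\xi)\,d\xi$, the operator $-P_3$ acts by applying to $W$ the operator
\[
H_k=-\Delta_y-|y|^2\Delta_\xi+k^2\big(|y-\zeta\bar y|^2+|y|^6\big).
\]
Let $\mathcal B=\{|y|^2+|\zeta|^2<9\}\subset\R^4$. Fix a smooth function $g(\xi)$ with $0\leq g\leq1$, equal to $1$ for $\xi_1\leq-1/2$ and to $0$ for $\xi_1\geq0$. Put $\delta=k^{-1/6}$. For $0\leq\theta\leq\pi$ we introduce coordinates $(Y,Z)\in\C^2$ by
\[
y=\delta e^{i\theta/2}+\delta^3Y,\qquad\zeta=e^{i\theta}+\delta^4Z,
\]
and we let $D_\theta(R)$ be the set where $|(Y,Z)|<R$.

\begin{lemma}\label{harnack}
There are $k_0$ and $C$ such that, for every $k\geq k_0$, the equation $H_kW_k=g$ has a distribution solution in $\mathcal B$ with $0\leq W_k\leq3$, and with $W_k\geq e^{-Ck^{2/3}}$ almost everywhere on $D_0(2)$.
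\end{lemma}

\begin{proof}
For $0<\nu\leq\delta^2$, let $W$ solve the elliptic Dirichlet problem
\[
(H_k-\nu\Delta_\xi)W=g\ \text{ in }\mathcal B,\qquad W=0\ \text{ on }\partial\mathcal B.
\]
By the maximum principle, $0\leq W\leq(9-|y|^2)/4$. In the coordinates $(Y,Z)$ the equation reads
\begin{equation}\label{scaled}
-\Delta_YW-\frac{|y|^2+\nu}{\delta^2}\Delta_ZW+\frac{|y-\zeta\bar y|^2+|y|^6}{\delta^6}\,W=\frac gk.
\end{equation}
For large $k$, on $D_\theta(8)$ we have $\delta/2\leq|y|\leq2\delta$ and $y-\zeta\bar y=O(\delta^3)$. So \eqref{scaled} is uniformly elliptic there, with bounded coefficients. It is in divergence form, because $y$ does not depend on $Z$. The weak Harnack inequality for non negative supersolutions \cite[Theorem 8.18]{GT} gives
\begin{equation}\label{wh}
\int_{D_\theta(4)}W\,dY\,dZ\leq C\inf_{D_\theta(2)}W,
\end{equation}
with $C$ independent of $k$, $\nu$ and $\theta$.

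On $D_\pi(4)$ we have $g=1$. Integrating \eqref{scaled} against a fixed non negative test function of $(Y,Z)$ and using \eqref{wh}, we get $\inf_{D_\pi(2)}W\geq c/k$.

If $|\theta-\theta'|\leq\delta^4/2$, then $D_{\theta'}(1)\subset D_\theta(2)$, and \eqref{wh} gives
\[
\inf_{D_{\theta'}(2)}W\geq c\inf_{D_\theta(2)}W.
\]
We can pass from $\theta=\pi$ to $\theta=0$ in $O(\delta^{-4})=O(k^{2/3})$ such steps. Hence $W\geq e^{-Ck^{2/3}}$ on $D_0(2)$. We take for $W_k$ a weak$^*$ limit in $L^\infty(\mathcal B)$ along a sequence $\nu\to0$.
\end{proof}

Let $\phi\in C_0^\infty(\mathcal B)$ be non negative and equal to one on $\mathcal O=\{|y|<1/2,\ |\zeta-1|<1/2\}$. We define the bounded function
\[
u(x,t,y)=\sum_{k\geq k_0}k^{-2}\int e^{ik(t+x\cdot\xi)}(\phi W_k)(y,\xi)\,d\xi,
\]
the sum being over integers. Let $\rho_0\in\Sigma$ be the point over the origin with $\zeta=\tau=1$ and $\eta=0$.

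We have $H_k(\phi W_k)=0$ in $\mathcal O$. Let $\phi_1(y)$ be a cutoff function supported in $\{|y|<1/2\}$ and equal to one near $0$. Then the Fourier transform of the tempered distribution $\phi_1P_3u$ vanishes in the open cone $\{|\zeta-\tau|<\tau/2\}$. By Parseval's formula, $\mathcal T_h(\phi_1P_3u)=O(e^{-c/h})$ near $\rho_0$. Thus $\rho_0\notin WF_1(P_3u)$.

On the other hand, computing the Gaussian integrals in $x$ and $t$ we find
\[
\mathcal T_{1/k}u(\rho_0)=\Big(\frac{2\pi}k\Big)^{3/2}\sum_{j\geq k_0}\frac1{j^2}\iint
e^{-\frac{k|y|^2}2-\frac{|j\zeta-k|^2+(j-k)^2}{2k}}\,\phi W_j\,dy\,d\xi.
\]
All the terms are non negative. We keep only the term $j=k$ and integrate over $D_0(2)$. This set has measure $c\delta^{14}$, and on it the exponent is $O(k^{2/3})$. By Lemma \ref{harnack}, $\mathcal T_{1/k}u(\rho_0)\geq e^{-C'k^{2/3}}$ for large $k$. This is incompatible with \eqref{FBI} when $s<3/2$, and Theorem \ref{T3} is proved. \qed

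\section{Appendix}

We prove Lemma \ref{weight}. The construction is the standard Hamilton--Jacobi deformation of \cite{S83}.

The function $\Psi$ extends holomorphically to a neighborhood in $\C^{2n}$ of the compact set $\{(z,\bar z):z\in\overline{U'}\}$. The local identities $\{\Psi,f_j\}=\sum_kc_{jk}f_k$ extend as well. After shrinking the neighborhood we therefore have in it
\begin{equation}\label{ideal}
|\{\Psi,f_j\}(z,w)|\leq C|f(z,w)|,\qquad j=1,\dots,d.
\end{equation}

Consider the real analytic Cauchy problem
\begin{equation}\label{HJ}
\partial_\eps\varphi_\eps=2\re\Psi(z,\partial\varphi_\eps),\qquad\varphi_0=|z|^2.
\end{equation}
By the Cauchy--Kovalevskaya theorem it has real valued analytic local solutions, and these patch together by uniqueness. We obtain a solution for $z$ near $\overline{U'}$ and $|\eps|$ small. It satisfies \eqref{phi}.

Fix $z_1\in\overline{U'}$ and a small $\eps>0$. Let $z(\vartheta)$, $0\leq\vartheta\leq\eps$, be the solution of
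\[
\dot z=-(\partial_w\Psi)(z,\partial\varphi_\vartheta(z)),\qquad z(\eps)=z_1,
\]
and put $w(\vartheta)=\partial\varphi_\vartheta(z(\vartheta))$. If $\eps_0$ is small, this curve stays in the region where \eqref{ideal} and \eqref{HJ} hold. Differentiating \eqref{HJ} with respect to $z_j$ we get
\[
\partial_\vartheta\partial_j\varphi_\vartheta=\partial_{z_j}\Psi+\sum_k\Big(\partial_{w_k}\Psi\,\partial_k\partial_j\varphi_\vartheta+\overline{\partial_{w_k}\Psi}\,\bar\partial_k\partial_j\varphi_\vartheta\Big).
\]
By the chain rule this says that $\dot w=\partial_z\Psi(z,w)$. Hence, by \eqref{PB},
\[
\frac d{d\vartheta}f_j(z(\vartheta),w(\vartheta))=i\{\Psi,f_j\}(z(\vartheta),w(\vartheta)).
\]
At $\vartheta=\eps$ the value of $f$ on the curve is $F(z_1)$. By \eqref{ideal} and Gronwall's inequality,
\[
|F(z_1)-f(z(0),w(0))|\leq C\eps|F(z_1)|.
\]
Since $w(0)=\overline{z(0)}$, the vector $f(z(0),w(0))$ is real. This proves \eqref{ImF}. \qed

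\end{document}
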